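\documentclass[a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\colim}{\operatorname{colim}}

\newcounter{counter}
\theoremstyle{plain}
\newtheorem{theorem}[counter]{Theorem}
\newtheorem{proposition}[counter]{Proposition}
\newtheorem{lem}[counter]{Lemma}

\begin{document}

\title[An elementary proof of $KH$-vanishing]{An elementary proof of the vanishing of
negative homotopy $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Kerz and Strunk that a noetherian scheme of dimension
$d$ has no homotopy $K$-groups in degrees below $-d$. It needs no cdh-descent, no flattening
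by blow-ups and no derived schemes. The argument also proves Weibel's vanishing conjecture for
$K$-theory itself, a theorem of Kerz, Strunk and Tamme.
\end{abstract}

\maketitle

\section{Introduction}

This note gives an elementary proof of the following theorem of Kerz and Strunk
\cite[Thm.~1]{KS}. We write $K$ for the non-connective $K$-theory of \cite{TT} and $KH$ for
Weibel's homotopy $K$-theory \cite[Sec.~IV.12]{KBook}.

\begin{theorem}\label{mainthm}
If $X$ is a noetherian scheme of Krull dimension $d<\infty$, then $KH_i(X)$ vanishes for every
$i<-d$.
\end{theorem}

We obtain it from a stronger statement, which is better suited to induction. The case $r=0$ is
the vanishing conjecture of Weibel \cite[Qu.~2.9]{Weibel}.

\begin{theorem}\label{thmK}
If $X$ is a noetherian scheme of Krull dimension at most $d$, then $K_i(\A^r_X)=0$ for all
$r\ge 0$ and $i<-d$.
\end{theorem}

The proof of Theorem~\ref{mainthm} in \cite{KS} rests on two deep results, cdh-descent for
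$KH$ \cite{Cisinski} and the flattening theorem of Raynaud--Gruson \cite{RG}. Kelly and Morrow
\cite[Rem.~3.4]{KM} gave a second proof, which combines cdh-descent with the cohomological
dimension and the points of the cdh-topology in order to reduce to valuation rings.
Theorem~\ref{thmK} is due to Kerz, Strunk and Tamme \cite[Thm.~B]{KST}, who use flattening and
derived blow-ups; see \cite{Kerz} for a shorter version of their argument and \cite{KeST} for
non-noetherian schemes.

The proof below uses only Bass's definition of negative $K$-groups and four standard facts
recalled in Section~\ref{sec.red}. Its main step shows, by induction on $d$, that a non-zero
class of degree $i<-d$ over a domain $A$ stays non-zero over $A[t]$ or over $A[t^{-1}]$, for
each non-zero fraction $t$. Zorn's lemma then carries the class to a valuation ring, where
Hilbert's syzygy theorem shows that it is zero.

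Several ideas are borrowed. Valuation rings enter as in \cite{KM}, and our use of Zorn's lemma
imitates their classical construction \cite[5.20, 5.21]{AM}. The divisor $W$ in the proof of
Proposition~\ref{propkey} is the derived blow-up of \cite{KST} in two elements, which here is
an ordinary scheme. Working with a derived blow-up of dimension at most $d$ goes back to
\cite{Kerz}. Lowering the dimension by localizing at $1+I$, as in the proof of
Proposition~\ref{proploc}, is a device from \cite{CLR}.

\section{Some reductions}\label{sec.red}

All rings are commutative. We use the following properties of $K$-theory.

\begin{itemize}
\item[(K1)] An open covering $X=U\cup U'$ of a noetherian scheme gives an exact sequence,
natural in the covering \cite[Thm.~8.1]{TT},
\[
K_{i+1}(U\cap U')\xrightarrow{\partial} K_i(X)\to K_i(U)\oplus K_i(U').
\]

\item[(K2)] For a cofiltered system of quasi-compact quasi-separated schemes with affine
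transition maps, $K_i(\lim X_\lambda)=\colim K_i(X_\lambda)$ \cite[Thm.~7.2]{TT}. In
particular $K_i$ commutes with filtered colimits of rings.

\item[(K3)] Let $R$ be a ring and $i<0$. Dividing $R$ by a nilpotent ideal does not change
$K_i(R)$ \cite[Lem.~II.2.2, Def.~III.4.1]{KBook}. Ideals $I,J$ with $I\cap J=0$ give the exact
sequence of Milnor and Bass \cite[Thm.~III.4.3]{KBook}
\[
K_{i+1}(R/(I+J))\to K_i(R)\to K_i(R/I)\oplus K_i(R/J).
\]

\item[(K4)] A projective morphism $p\colon W\to X$ of finite Tor-dimension between noetherian
schemes induces maps $p_*\colon K_i(W)\to K_i(X)$ for $i\in\ZZ$, and $p_*p^*$ is
multiplication by $[Rp_*\sO_W]\in K_0(X)$ \cite[3.16, 3.17, 6.5]{TT}.
\end{itemize}

For $r\ge 0$ put $K^r_i(X)=K_i(\A^r_X)$, and likewise for rings. Properties (K1)--(K3) hold
for $K^r_i$ as well, as one sees by applying them after adjoining $r$ variables. Let $(*_d)$
denote the assertion of Theorem~\ref{thmK} for a given $d$ and all $X$, $r$ and $i<-d$. The
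assertion $(*_{-1})$ concerns only the empty scheme, so it is true.

\begin{proposition}\label{proploc}
Let $d\ge 0$ and $i<-d$, and assume $(*_{d-1})$. Let $X$ be a noetherian scheme of dimension
at most $d$, covered by affine open subschemes $U_1,\dots,U_n$. If $\xi\in K^r_i(X)$ vanishes
on every irreducible component of every $U_j$, taken with its reduced structure, then $\xi=0$.
\end{proposition}

\begin{proof}
First let $n=1$, so that $X=\Spec R$. By (K3) we may assume that $R$ is reduced. We use
induction on the number of its minimal primes $\fp_1,\dots,\fp_m$, the case $m\le 1$ being
trivial. Put $I=\fp_1$ and $J=\fp_2\cap\dots\cap\fp_m$. Then $I\cap J=0$, and $\xi$ vanishes
over $R/I$ by assumption and over $R/J$ by induction. No minimal prime contains $I+J$, so
$\dim R/(I+J)\le d-1$. As $i+1<-(d-1)$, we get $K^r_{i+1}(R/(I+J))=0$ from $(*_{d-1})$. Hence
$\xi=0$ by (K3).

Now let $n>1$, and put $U=U_1=\Spec R$ and $U'=U_2\cup\dots\cup U_n$. By induction on $n$ the
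class $\xi$ vanishes on $U$ and on $U'$, so by (K1) we have $\xi=\partial\eta$ with
$\eta\in K^r_{i+1}(U\cap U')$. The set $X\setminus U'$ is closed in $U$, say the zero locus of
the ideal $I\subseteq R$. For $s\in 1+I$ the open set $D(s)=\Spec R[1/s]$ contains this locus,
so $X=D(s)\cup U'$. The schemes $D(s)\cap U'$ form a cofiltered system with affine transition
maps. Its limit is the noetherian scheme
\[
Y=\{\fp\in\Spec R' \mid \fp\not\supseteq IR'\},\qquad R'=(1+I)^{-1}R .
\]
All elements of $1+IR'$ are units, so all maximal ideals of $R'$ contain $IR'$. Thus every
chain of primes in $Y$ can be prolonged in $\Spec R'$, and $\dim Y\le d-1$. Therefore
$K^r_{i+1}(Y)=0$, and by (K2) the class $\eta$ vanishes on $D(s)\cap U'$ for some $s$.
Naturality of (K1) gives $\xi=\partial(\eta|_{D(s)\cap U'})=0$.
\end{proof}

\medskip

The next proposition takes the place of cdh-descent.

\begin{proposition}\label{propkey}
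Let $d\ge 0$ and $i<-d$, and assume $(*_{d-1})$. Let $A$ be a noetherian domain of dimension
at most $d$ and let $t$ be a non-zero element of its fraction field. Then the map
\[
K^r_i(A)\to K^r_i(A[t])\oplus K^r_i(A[t^{-1}])
\]
is injective.
\end{proposition}

\begin{proof}
Write $t=a/b$ with $a,b\in A\setminus\{0\}$. Let $W\subset\PP^1_A=\Proj A[x,y]$ be the divisor
$bx=ay$, with projection $p\colon W\to\Spec A$. The exact sequence
\[
0\to\sO_{\PP^1_A}(-1)\xrightarrow{\,bx-ay\,}\sO_{\PP^1_A}\to\sO_W\to 0
\]
shows that $p$ has finite Tor-dimension. It also shows that $Rp_*\sO_W\simeq\sO_{\Spec A}$,
since $R\Gamma(\PP^1_A,\sO(-1))=0$ and $R\Gamma(\PP^1_A,\sO)=A$. The same holds with $A$
replaced by a polynomial ring over $A$. So by (K4) the map $p^*\colon K^r_i(A)\to K^r_i(W)$ is
injective.

Suppose that $\xi\in K^r_i(A)$ vanishes over $A[t]$ and over $A[t^{-1}]$. We show that
$p^*\xi=0$ by means of Proposition~\ref{proploc}. We have $\dim W\le d$, because $W$ is a
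proper closed subset of the irreducible scheme $\PP^1_A$, whose dimension is $\dim A+1$
\cite[Cor.~10.13]{Eis}. The scheme $W$ is covered by the two charts
\[
\Spec A[T]/(bT-a)\qquad\text{and}\qquad \Spec A[T]/(aT-b).
\]
By symmetry it is enough to show that $\xi$ vanishes over $A[T]/\fq$ for each prime $\fq$
which is minimal over $(bT-a)$. There are two cases.

Let $b\notin\fq$. Inverting $b$ turns $A[T]/(bT-a)$ into the domain $A[1/b]$, so by minimality
$\fq$ is the kernel of the map $A[T]\to A[1/b]$ sending $T$ to $t$. Hence $A[T]/\fq=A[t]$, and
here $\xi$ vanishes by assumption.

Let $b\in\fq$. Then $\fp=\fq\cap A$ contains $b$ and $a$, so $bT-a\in\fp[T]\subseteq\fq$, and
$\fq=\fp[T]$ by minimality. Since $\fp\ne0$ we have $\dim A/\fp\le d-1$, so $(*_{d-1})$ gives
\[
K^r_i(A[T]/\fq)=K^{r+1}_i(A/\fp)=0. \qedhere
\]
\end{proof}

\medskip

The last ingredient is contained in \cite[Thm.~1.3]{KM}, where the proof quotes \cite{RG}. We
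give a direct proof. The method, homogenizing and applying Nakayama's lemma in each degree, is
familiar from \cite[Tag~053E]{Stacks}.

\begin{proposition}\label{propval}
If $V$ is a valuation ring, then $K^r_i(V)=0$ for all $r\ge 0$ and $i<0$.
\end{proposition}

\begin{proof}
Put $k=-i$, $n=k+r$ and $R=V[T_1^{\pm1},\dots,T_k^{\pm1},T_{k+1},\dots,T_n]$. By its definition
\cite[Def.~III.4.1]{KBook}, the group $K^r_{-k}(V)$ is a quotient of $K_0(R)$ in which the
class $[R]$ becomes zero. So it suffices to show that each finitely generated projective
$R$-module $P$ has a finite resolution by finitely generated free modules.

Let $S=V[x_0,\dots,x_n]$ with the standard grading and let $f=x_0x_1\cdots x_k$. Setting
$T_j=x_j/x_0$ identifies $S[1/f]$ with $R[x_0^{\pm1}]$, where $R$ sits in degree zero. Choose
finitely many generators of $P$ and let $M$ be the graded $S$-submodule of $P[x_0^{\pm1}]$
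which they generate. Then $M[1/f]=P[x_0^{\pm1}]$. Each graded piece of $M$ is finitely
generated and torsion-free over the valuation ring $V$, hence free.

\begin{lem}\label{lemres}
The module $M$ has a finite resolution by finitely generated graded free $S$-modules.
\end{lem}

Inverting $f$ and taking the part of degree zero is an exact functor. It sends $M$ to $P$ and
each shift $S(j)$ to a free $R$-module of rank one. So Lemma~\ref{lemres} yields the required
resolution of $P$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemres}]
A bar denotes reduction modulo the maximal ideal of $V$. As $\bar S$ is a polynomial ring over
a field, Hilbert's syzygy theorem \cite[Thm.~1.13]{Eis} provides a resolution
\[
0\to G_\ell\to\dots\to G_0\to\bar M\to 0
\]
by finitely generated graded free $\bar S$-modules. We show by induction on $\ell$ that such a
resolution lifts to $S$, for any graded $S$-module $M$ whose graded pieces are free of finite
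rank over $V$.

If $\ell=-1$, that is $\bar M=0$, then $M=0$. Otherwise lift $G_0\to\bar M$ to a graded map
$F\to M$, where $F$ is a finitely generated graded free $S$-module with $\bar F=G_0$. This map
is surjective by Nakayama's lemma over $V$, applied in each degree. Let $N$ be its kernel. The
sequence $0\to N\to F\to M\to 0$ splits over $V$ in each degree. Hence the graded pieces of
$N$ are free of finite rank and $\bar N=\ker(G_0\to\bar M)$. Now apply the induction
hypothesis to $N$ and the resolution $0\to G_\ell\to\dots\to G_1\to\bar N\to 0$.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}

We first prove Theorem~\ref{thmK}, by induction on $d$. Let $d\ge 0$, assume $(*_{d-1})$, and
fix $r\ge 0$ and $i<-d$. By Proposition~\ref{proploc} it suffices to show that $K^r_i(A)=0$
for every noetherian domain $A$ of dimension at most $d$.

Let $L$ be the fraction field of $A$. For $t\in L$ the ring $A[t]$ is the quotient of the
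domain $A[T]$ by a non-zero ideal, so $\dim A[t]<\dim A[T]\le d+1$. Repeating this, we see
that every finitely generated $A$-subalgebra of $L$ is a noetherian domain of dimension at
most $d$.

Suppose that $\xi\in K^r_i(A)$ is not zero. Consider the set of all rings $B$ with
$A\subseteq B\subseteq L$ such that the image of $\xi$ in $K^r_i(B)$ is not zero. This set
contains $A$, and by (K2) it contains the union of each of its non-empty chains. By Zorn's
lemma it has a maximal element $V$.

Proposition~\ref{propval} shows that $V$ is not a valuation ring. So there is a $t\in L^\times$
with $t\notin V$ and $t^{-1}\notin V$. By maximality, $\xi$ vanishes over $V[t]$ and over
$V[t^{-1}]$. By (K2) there is a finitely generated $A$-subalgebra $B\subseteq V$ such that
$\xi$ already vanishes over $B[t]$ and over $B[t^{-1}]$. Proposition~\ref{propkey}, applied to
$B$, shows that $\xi$ vanishes over $B$, and hence over $V$. This contradiction proves $(*_d)$,
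and with it Theorem~\ref{thmK}.

Finally, let $X$ be noetherian of dimension $d$. By definition $KH(X)$ is the homotopy colimit
of a simplicial spectrum whose term in degree $r$ is $K(X\times\Delta^r)$, where
$\Delta^r\cong\A^r_\ZZ$ is the algebraic $r$-simplex. By Theorem~\ref{thmK} these terms have
no homotopy groups in degrees below $-d$. This property is preserved by homotopy colimits of
spectra, so $KH_i(X)=0$ for $i<-d$. \qed

\begin{thebibliography}{10}

\bibitem{AM}
Michael~F. Atiyah and Ian~G. Macdonald.
\newblock {\em Introduction to commutative algebra}.
\newblock Addison-Wesley, Reading, MA, 1969.

\bibitem{Cisinski}
Denis-Charles Cisinski.
\newblock Descente par \'eclatements en {$K$}-th\'eorie invariante par homotopie.
\newblock {\em Ann. of Math. (2)}, 177(2):425--448, 2013.

\bibitem{CLR}
Thierry Coquand, Henri Lombardi, and Marie-Fran\c{c}oise Roy.
\newblock An elementary characterization of {K}rull dimension.
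\newblock In {\em From sets and types to topology and analysis}, volume~48 of {\em Oxford Logic
  Guides}, pages 239--244. Oxford University Press, Oxford, 2005.

\bibitem{Eis}
David Eisenbud.
\newblock {\em Commutative algebra with a view toward algebraic geometry}, volume 150 of {\em
  Graduate Texts in Mathematics}.
\newblock Springer-Verlag, New York, 1995.

\bibitem{KM}
Shane Kelly and Matthew Morrow.
\newblock {$K$}-theory of valuation rings.
\newblock {\em Compos. Math.}, 157(6):1121--1142, 2021.
\newblock Numbering as in arXiv:1810.12203.

\bibitem{KeST}
Shane Kelly, Shuji Saito, and Georg Tamme.
\newblock On pro-cdh descent on derived schemes.
\newblock {\em Geom. Topol.}, 30(1):337--372, 2026.

\bibitem{Kerz}
Moritz Kerz.
\newblock On negative algebraic {$K$}-groups.
\newblock In {\em Proceedings of the International Congress of Mathematicians, Rio de Janeiro
  2018, Vol.~II}, pages 163--172. World Scientific, 2018.

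\bibitem{KS}
Moritz Kerz and Florian Strunk.
\newblock On the vanishing of negative homotopy {$K$}-theory.
\newblock {\em J. Pure Appl. Algebra}, 221(7):1641--1644, 2017.

\bibitem{KST}
Moritz Kerz, Florian Strunk, and Georg Tamme.
\newblock Algebraic {$K$}-theory and descent for blow-ups.
\newblock {\em Invent. Math.}, 211(2):523--577, 2018.

\bibitem{RG}
Michel Raynaud and Laurent Gruson.
\newblock Crit\`eres de platitude et de projectivit\'e. {T}echniques de platification d'un
  module.
\newblock {\em Invent. Math.}, 13:1--89, 1971.

\bibitem{Stacks}
The Stacks Project Authors.
\newblock {\em The Stacks Project}.
\newblock \texttt{https://stacks.math.columbia.edu}.

\bibitem{TT}
R.~W. Thomason and Thomas Trobaugh.
\newblock Higher algebraic {$K$}-theory of schemes and of derived categories.
\newblock In {\em The {G}rothendieck {F}estschrift, {V}ol.\ {III}}, volume~88 of {\em Progr.
  Math.}, pages 247--435. Birkh\"auser Boston, Boston, MA, 1990.

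\bibitem{Weibel}
Charles~A. Weibel.
\newblock {$K$}-theory and analytic isomorphisms.
\newblock {\em Invent. Math.}, 61(2):177--197, 1980.

\bibitem{KBook}
Charles~A. Weibel.
\newblock {\em The {$K$}-book}, volume 145 of {\em Graduate Studies in Mathematics}.
\newblock American Mathematical Society, Providence, RI, 2013.

\end{thebibliography}
\end{document}
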